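\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\fin}{\hfill$\Box$\par\medskip}

\begin{document}
\title{\bf Global Weak Solutions of the Two-Phase Muskat Equation for All Finite Energy Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the contour equation of the two-dimensional stable Muskat problem, with equal viscosities and no surface tension, has a global weak solution for every initial graph in $L^2(\R)$. No condition on the size or on the slope is needed. The solutions satisfy an entropy condition and agree with the classical solution as long as it exists. Since the energy dissipation gives no compactness, we use a compensation argument to show that the velocity is affine in the vertical variable wherever approximate solutions oscillate. We then prove that such a velocity cannot create oscillations.
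\end{abstract}
{\small {\bf Key words.} Muskat problem, weak solutions, large data, compensated compactness, kinetic formulation.}\par
{\small {\bf MSC 2020.} 35Q35, 76S05, 35D30, 35L65, 35R35.}
\tableofcontents

\section{Introduction}
The motion of the interface between two fluids in a porous medium has been studied since the work of Muskat \cite{Mus} in the 1930s. For two fluids of equal viscosity in a vertical plane with coordinates $(x,z)$, the density $\rho$ and the velocity $u=(u_1,u_2)$ satisfy
\begin{equation}\label{ipm}
\partial_t\rho+\dv(\rho u)=0,\qquad u=-\nabla P-\rho e_2,\qquad \dv u=0\,.
\end{equation}
In the stable regime the heavy fluid lies below a graph, and after a normalization $\rho=\chi_f:=\one_{\{z<f(t,x)\}}$. For smooth $f$, the system (\ref{ipm}) reduces to the {\it Muskat equation} (see \cite{CG,CCGS})
\begin{equation}\label{muskat}
\partial_tf=\partial_x\Psi[f],\qquad \Psi[f](x)=\frac1{2\pi}\,{\rm p.v.}\!\int_\R\arctan\Big(\frac{f(x)-f(y)}{x-y}\Big)dy\,.
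\end{equation}
Smooth decaying solutions satisfy $\frac{d}{dt}\frac12\|f\|_{L^2}^2=-D(f)$, where
\begin{equation}\label{diss}
D(f)=\frac1{4\pi}\iint_{\R^2}\log\Big(1+\Big|\frac{f(x)-f(y)}{x-y}\Big|^2\Big)dx\,dy\,.
\end{equation}
This identity is due to Constantin, C\'ordoba, Gancedo and Strain \cite{CCGS}. They also observed that $D(f)\le C\|f\|_{L^1}$, so that the dissipation controls no derivative of $f$. The usual construction of weak solutions from an energy estimate is therefore not available.

Global weak solutions of (\ref{muskat}) were obtained in \cite{CCGS} for bounded data with $\|f_0'\|_{L^\infty}<1$, and by Deng, Lei and Lin \cite{DLL} for monotone Lipschitz data. Global classical solutions were obtained by Cameron \cite{Ca} when $(\sup f_0')(\sup(-f_0'))<1$, and by C\'ordoba and Lazar \cite{CL} and Alazard and Nguyen \cite{AN} under smallness conditions in $\dot H^{3/2}$. All these results propagate a bound on derivatives of $f$. For general data the slope can become infinite in finite time, as shown by Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CCFGL}. Arbitrary periodic Lipschitz data have been treated for the one-phase problem \cite{DGN}, which is a different equation and has a comparison principle. To our knowledge, the existence of global weak solutions of (\ref{muskat}) was open even for general $f_0\in C_c^\infty(\R)$.

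It is useful to recall how one proceeds for a scalar conservation law $\partial_tf=\partial_x\psi(f)$, whose solutions also develop vertical tangents. Lions, Perthame and Tadmor \cite{LPT} wrote the entropy condition as
\[
\partial_t\chi_f-\psi'(z)\,\partial_x\chi_f=\partial_zm,\qquad m\ge0\,.
\]
If $\rho$ is a weak limit of such functions $\chi_f$, the argument of Tartar \cite{Ta} shows that $\psi'$ is constant on each interval $\{z:\ 0<\rho(t,x,z)<1\}$. The remaining oscillations are excluded by the $L^1$ contraction property (DiPerna \cite{DP}). In (\ref{ipm}), the smooth field $(-\psi'(z),0)$ is replaced by a singular integral of $\chi_f$, which is as rough as $\chi_f$ and oscillates with it. The contraction argument does not apply to such a field.

\medskip

In this paper we solve the existence problem in the whole energy space. We denote by $u[\rho]$ the velocity given by Darcy's law (see Section \ref{notation}).

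\begin{Definition}\label{def}
Let $f_0\in L^2(\R)$. A function $f\in C([0,\infty);L^1_{loc}(\R))\cap L^\infty(0,\infty;L^2(\R))$ with $f(0)=f_0$ is an entropy solution if it satisfies (\ref{muskat}) in the sense of distributions and there is a measure $m\ge0$ on $(0,\infty)\times\R^2$ such that
\begin{equation}\label{kin}
\partial_t\chi_f+\dv(\chi_f\,u[\chi_f])=\partial_zm
\end{equation}
in the sense of distributions and, for every $t>0$,
\begin{equation}\label{energy}
\frac12\|f(t)\|_{L^2}^2+\int_0^tD(f)\,d\tau+m\big((0,t)\times\R^2\big)\le\frac12\|f_0\|_{L^2}^2\,.
\end{equation}
\end{Definition}

Our main results are the following.

\begin{Theorem}\label{thexist}
For every $f_0\in L^2(\R)$ the Muskat equation has a global entropy solution with datum $f_0$.\hfill$\Box$
\end{Theorem}

\begin{Theorem}\label{thcomp}
Let $f^n$ be entropy solutions with $f^n(0)\to f_0$ in $L^2(\R)$. Then a subsequence converges in $C([0,T];L^1_{loc}(\R))$, for every $T$, to an entropy solution with datum $f_0$.\hfill$\Box$
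\end{Theorem}

Entropy solutions continue the classical solutions of \cite{CG} beyond their lifespan, and they obey the maximum principle.

\begin{Theorem}\label{thws}
Let $f$ be an entropy solution.
\begin{itemize}
\item[i)] If $g\in C([0,T];H^3(\R))$ solves (\ref{muskat}), then for $0\le t\le T$
\[
\|f(t)-g(t)\|_{L^2}\le\|f(0)-g(0)\|_{L^2}\exp\Big(C\int_0^t\|\partial_x^2g\|_{L^\infty}d\tau\Big),
\]
where $C$ depends only on $\sup|\partial_xg|$.
\item[ii)] If $f(0)$ is bounded, then $\|f(t)\|_{L^\infty}\le\|f(0)\|_{L^\infty}$ for all $t\ge 0$.\hfill$\Box$
\end{itemize}
\end{Theorem}

Let us make the scope of these statements precise. They concern the contour equation (\ref{muskat}). The function $\chi_f$ solves (\ref{ipm}) exactly when $m=0$, and we do not expect this after the interface has turned over. The measure $m$ describes the vertical collapse of overhangs, as for shocks in Brenier's scheme \cite{Br}. Continuations of (\ref{ipm}) itself past the turning, with a mixing zone and for a short time, are constructed in \cite{CFM}. We do not prove uniqueness beyond Theorem \ref{thws}, and we do not treat the data of infinite energy allowed in \cite{CCGS,DLL}.

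\medskip

Theorems \ref{thexist} and \ref{thcomp} follow from two facts. The first one is a gain of regularity for stably stratified densities. For $E>0$, let $\M_E$ be the set of measurable $\rho\colon\R^2\to[0,1]$ which are nonincreasing in $z$ and satisfy $\iint z\,(\rho-\one_{\{z<0\}})\,dx\,dz\le E$. Thus $\chi_f\in\M_E$ means $\frac12\|f\|_{L^2}^2\le E$.

\begin{Theorem}\label{thvel}
Let $\rho\in\M_E$, let $\psi[\rho]$ be its stream function and let $1<p<\infty$.
\begin{itemize}
\item[i)] $\|\psi[\rho]\|_{L^\infty}\le C(E)$, and $\|u[\rho]\|_{L^p(B)}\le C(p,E)$ for every unit disc $B$.
\item[ii)] If $\rho_n\in\M_E$ converges weakly-$*$ to $\rho$, then $\psi[\rho_n]\to\psi[\rho]$ locally uniformly, and $u[\rho_n]+\rho_ne_2\to u[\rho]+\rho e_2$ strongly in $L^p_{loc}$.
\item[iii)] For $k\in C_c^\infty(\R)$, the function $a_k(x)=\int k(z)\,u_1[\rho](x,z)\,dz$ is Lipschitz, with $|a_k'|\le\frac1\pi\|\hat k\|_{L^1}$.\hfill$\Box$
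\end{itemize}
\end{Theorem}

The second fact takes the place of the $L^1$ contraction. It assumes no differentiability of the velocity outside the {\it mixing zone} $\{0<\rho<1\}$.

\begin{Theorem}\label{thrigid}
Let $\rho\colon\R_t\times\R^2\to[0,1]$ be Borel and nonincreasing in $z$, and set $J(t,x)=\{z:\ 0<\rho(t,x,z)<1\}$. Let $u\in L^2(\R^3;\R^2)$ satisfy $\dv u=0$ and let $m\ge0$ be a finite measure, both vanishing outside $[0,T]\times\R^2$. Assume that
\begin{equation}\label{genkin}
\partial_t\rho+\dv(\rho u)=\partial_zm\qquad\mbox{in }\mathcal D'(\R^3)\,,
\end{equation}
and that there are Borel functions $a,b,c$ of $(t,x)$ such that, with $0\cdot\infty=0$,
\begin{equation}\label{affine}
u=(a,\,bz+c)\ \mbox{ a.e. on }\{0<\rho<1\},\qquad |b|\,|J|\in L^1_{loc}(\R^2)\,.
\end{equation}
If $\rho\in\{0,1\}$ a.e. for $t<0$, then $\rho\in\{0,1\}$ a.e. for $t>T$.\hfill$\Box$
\end{Theorem}

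The proof of Theorem \ref{thrigid} has three steps.
\begin{itemize}
\item[i)] We follow heavy and light particles backward in time. In that direction, $m$ can only raise the heavy particles and lower the light ones.
\item[ii)] Mixing means that heavy particles lie directly above light ones. Almost every such pair stays on a common vertical line as long as its gap is positive.
\item[iii)] The gap then closes at relative rate at most $|b|$, which is integrable along almost every trajectory. Hence it never closes, and the mixing was already present initially.
\end{itemize}
The representation of a subgraph and of its complement by trajectories with jumps was developed for conservation laws by Bianchini, Bonicatto and Marconi (see \cite{Ma}). Our construction of the trajectories follows the proof of Ambrosio's superposition principle \cite[Theorem 8.2.1]{AGS}. Step ii) uses cumulative masses as Lagrangian labels, a classical device in one dimension (see for instance \cite{Gu}).

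\medskip

The plan of the paper is the following.
\begin{itemize}
\item[-] Section \ref{notation} fixes the notation and recalls the div-curl lemma.
\item[-] In Section \ref{secvel} we prove Theorem \ref{thvel}.
\item[-] In Section \ref{secrigid} we prove Theorem \ref{thrigid}.
\item[-] In Section \ref{secws} we prove Theorem \ref{thws}. This section is not used in the sequel.
\item[-] In Section \ref{secexist} we show that limits of approximate solutions satisfy (\ref{genkin}) and (\ref{affine}), and we deduce Theorems \ref{thexist} and \ref{thcomp}.
\end{itemize}

\section{Notations and Definitions}\label{notation}
The operators $\nabla$, $\dv$ and $\Delta$ act on $(x,z)$. A hat denotes the Fourier transform in $z$ only, $\hat k(\xi)=\int k(z)e^{-iz\xi}dz$. In integrals over $(x,y)$ we write $h=x-y$ and $Qf=(f(x)-f(y))/h$.

The set $\M_E$ is weakly-$*$ compact in $L^\infty(\R^2)$. For $\rho\in\M_E$ we set
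\[
\sigma=\rho-\one_{\{z<0\}},\qquad s(x)=\int|\sigma(x,z)|\,dz\,.
\]
Since $|\sigma|\le1$ and $z\sigma=|z||\sigma|$, we have $s^2\le4\int z\sigma\,dz$, and so $\|s\|_{L^2}^2\le4E$. For a.e.\ $x$, $\nu_x=-\partial_z\rho(x,\cdot)$ is a probability measure, and
\begin{equation}\label{sigmahat}
i\xi\,\hat\sigma(x,\xi)=1-\hat\nu_x(\xi)\,.
\end{equation}

\begin{Definition}
The stream function and the velocity of $\rho\in\M_E$ are
\begin{equation}\label{psi}
\psi[\rho](x,z)=-\frac1{2\pi}\iint\frac{h\ \sigma(y,\zeta)}{h^2+(z-\zeta)^2}\,d\zeta\,dy,\qquad u[\rho]=(-\partial_z\psi,\partial_x\psi)\,.
\end{equation}
\end{Definition}
The integral converges absolutely, because
\begin{equation}\label{tail}
\int\frac{|h|\,|\sigma(y,\zeta)|}{h^2+(z-\zeta)^2}\,d\zeta\le\min\Big(\pi,\frac{s(y)}{|h|}\Big)\,.
\end{equation}
We have $\Delta\psi=-\partial_x\rho$, which is Darcy's law. If $\rho=\chi_f$, integration in $\zeta$ gives
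\[
\psi[\chi_f](x,z)=\frac1{2\pi}\int\Big(\arctan\frac{z-f(y)}h-\arctan\frac zh\Big)dy\,.
\]
The last term is odd in $h$. Hence $\Psi[f]$ is well defined for every $f\in L^2$, and
\begin{equation}\label{trace}
\Psi[f](x)=\psi[\chi_f](x,f(x))\,.
\end{equation}

We shall use the div-curl lemma of Murat and Tartar, combined with Murat's compactness lemma, in the following form (see \cite{Ta} and \cite[Chapters 1 and 5]{Ev}).

\begin{Lemma}\label{divcurl}
Let $U^n\rightharpoonup U$ and $V^n\rightharpoonup V$ weakly in $L^p_{loc}(\R^2;\R^2)$ for some $p>2$. Assume that the divergence of each sequence is the sum of a sequence which is locally bounded in measures and of a sequence which tends to $0$ in $H^{-1}_{loc}$. Then $\det(U^n,V^n)\to\det(U,V)$ in $\mathcal D'$.
\end{Lemma}

\section{Estimates for the Velocity : Proof of Theorem \ref{thvel}}\label{secvel}

\noindent$\bullet$ Proof of i). The bound on $\psi$ follows from (\ref{tail}) and $s\in L^2$. The bound on $u$ is the interior Calder\'on--Zygmund estimate for $\Delta\psi=-\partial_x\rho$.

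\medskip
\noindent$\bullet$ Proof of ii). The kernel in (\ref{psi}) is integrable on the strip $|h|\le R$. By (\ref{tail}), the rest of the plane contributes at most $C(E/R)^{1/2}$. Hence $\psi[\rho_n]\to\psi[\rho]$ pointwise, and locally uniformly by i) with $p>2$.

It follows that $v_n=u[\rho_n]+\rho_ne_2$ converges weakly in $L^p_{loc}$ to $u[\rho]+\rho e_2$. Moreover
\[
{\rm curl}\,v_n=\Delta\psi[\rho_n]+\partial_x\rho_n=0,\qquad\dv v_n=\partial_z\rho_n\,,
\]
and $-\partial_z\rho_n$ is a positive measure with mass $1$ on each vertical strip of width $1$. For $\theta\in C_c^\infty(\R^2)$, the divergence and the curl of $\theta v_n$ are thus bounded measures with a fixed compact support. Since $\theta v_n$ is recovered from them by convolution with locally integrable kernels, it is precompact in $L^1$. Interpolation with i) gives the claim.

\medskip
\noindent$\bullet$ Proof of iii). For fixed $h$, the kernel in (\ref{psi}) is a multiple of the Poisson kernel. Therefore
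\[
\hat\psi(x,\xi)=-\frac12\int{\rm sgn}(h)\,e^{-|\xi||h|}\,\hat\sigma(y,\xi)\,dy\,.
\]
As $|\hat\sigma|\le s$, this function is $O(|\xi|^{-1/2})$, and by Fubini's theorem it is the distributional Fourier transform of $\psi(x,\cdot)$. For $\xi\ne0$ we differentiate and find
\begin{equation}\label{dxpsi}
\partial_x\hat\psi(x,\xi)=\frac{|\xi|}2\int e^{-|\xi||h|}\big(\hat\sigma(y,\xi)-\hat\sigma(x,\xi)\big)dy\,.
\end{equation}
By (\ref{sigmahat}) we get $|\xi\,\partial_x\hat\psi|\le2$. Since $a_k(x)=\int k'(z)\psi(x,z)\,dz$, Parseval's formula gives iii).\fin

The same computation identifies the dissipation for rough graphs.

\begin{Lemma}\label{lemD}
For every $f\in L^2(\R)$ we have $\|u[\chi_f]\|_{L^2(\R^2)}^2=D(f)$ in $[0,\infty]$.
\end{Lemma}
{\bf Proof.} For $\xi\neq0$, the function $\hat\psi(\cdot,\xi)$ belongs to $H^1(\R)$ and solves $(\xi^2-\partial_x^2)\hat\psi=\partial_x\hat\sigma$. We use (\ref{dxpsi}), symmetrize, and apply (\ref{sigmahat}) with $\nu_x=\delta_{f(x)}$:
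\begin{align*}
\int\big(|\partial_x\hat\psi|^2+\xi^2|\hat\psi|^2\big)dx&=-\int\hat\sigma\,\overline{\partial_x\hat\psi}\,dx\\
&=\iint e^{-|\xi||h|}\,\frac{1-\cos\big(\xi(f(x)-f(y))\big)}{2|\xi|}\,dx\,dy\,.
\end{align*}
We conclude by Plancherel's theorem and the formula
\begin{equation}\label{ell}
\int_\R e^{-|\xi||h|}\,\frac{1-\cos(\xi\lambda)}{|\xi|}\,d\xi=\log\Big(1+\frac{\lambda^2}{h^2}\Big)=:\ell_h(\lambda)\,.
\end{equation}
\fin

\section{Trajectories in the Mixing Zone : Proof of Theorem \ref{thrigid}}\label{secrigid}
We work under the assumptions of Theorem \ref{thrigid}, with a Borel representative of $u$. Set $T_1=T+1$, $\rho^+=\rho$ and $\rho^-=1-\rho$. Since $\dv u=0$,
\begin{equation}\label{cont}
\partial_t\rho^\pm+\dv(\rho^\pm u\mp me_2)=0\,.
\end{equation}
For $t>T$ the functions $\rho^\pm$ do not depend on $t$. We denote them by $\rho_T^\pm$.

Let $\Omega$ be the Polish space of triples $\gamma=(X,Y,L)$, where $X,Y\in C([-1,T_1])$ and $L$ is a finite nonnegative measure on $[-\frac12,T+\frac12]$, with the weak topology for $L$. The heights of a heavy and of a light particle are
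\[
Z^\pm(t)=Y(t)\pm L\big((t,T_1]\big)\,.
\]
They are right-continuous. The function $Z^+$ jumps only downward and $Z^-$ only upward. Convergence in $\Omega$ implies convergence of $Z^\pm(t)$ for all but countably many $t$.

\begin{Lemma}\label{paths}
For every square $K\subset\R^2$ there are finite measures $\PP^\pm$ on $\Omega$ such that:
\begin{itemize}
\item[a)] the image of $dt\otimes\PP^\pm$ by $(t,\gamma)\mapsto(t,X(t),Z^\pm(t))$ is at most $\rho^\pm\,dt\,dx\,dz$;
\item[b)] the law of $(X,Y)(T_1)$ is $\one_K\rho_T^\pm\,dx\,dz$;
\item[c)] for $\PP^\pm$-a.e.\ $\gamma$, we have $X,Y\in H^1$ and $(\dot X,\dot Y)=u(t,X,Z^\pm)$ for a.e.\ $t$.
\end{itemize}
\end{Lemma}
{\bf Proof.} Let $\omega_\delta$, $0<\delta<\frac12$, be a standard mollifier on $\R^3$ supported in the ball of radius $\delta$. Set
\[
\rho_\delta=\rho^\pm*\omega_\delta+\delta,\qquad w_\delta=\frac{(\rho^\pm u)*\omega_\delta}{\rho_\delta},\qquad l_\delta=\frac{m*\omega_\delta}{\rho_\delta}\,.
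\]
The field $w_\delta\mp l_\delta e_2$ is smooth, bounded and Lipschitz. By (\ref{cont}), $\rho_\delta$ solves the corresponding continuity equation. We follow the trajectories $(X,Z)$ of this field backward from time $T_1$, with final law $\one_K\rho_\delta(T_1)$. We put $L=l_\delta(t,X,Z)\,dt$ and define $Y$ by $Z=Z^\pm$, so that $(\dot X,\dot Y)=w_\delta(t,X,Z^\pm)$.

This gives a measure $\PP_\delta$ on $\Omega$ under which the law of $(X,Z^\pm)(t)$ is at most $\rho_\delta(t)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
|(\rho^\pm F)*\omega_\delta|^2\le\rho_\delta\,(|F|^2*\omega_\delta)\qquad\mbox{for }F\in L^2\,.
\end{equation}
Therefore
\[
\int_\Omega\Big(\int(\dot X^2+\dot Y^2)\,dt+L(\R)\Big)d\PP_\delta\le\|u\|_{L^2}^2+m(\R^3)\,.
\]
The family $\PP_\delta$ is thus bounded and tight. Let $\PP^\pm$ be a weak limit along a sequence $\delta\to0$. Properties a) and b) pass to the limit.

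To prove c), we set for a Borel field $F\in L^2$
\[
N_F(\gamma)=\min\Big\{1,\ \sup_t\Big|(X,Y)(T_1)-(X,Y)(t)-\int_t^{T_1}F(\tau,X,Z^\pm)\,d\tau\Big|\Big\}\,.
\]
By a), it is defined $\PP^\pm$-a.e. If $F\in C_c(\R^3;\R^2)$, then $N_F$ is continuous on $\Omega$, and $\int N_F^2\,d\PP_\delta\le(T+2)\iiint|w_\delta-F|^2\rho_\delta$. We write
\[
\rho_\delta(w_\delta-F)=(\rho^\pm(u-F))*\omega_\delta+\big[(\rho^\pm F)*\omega_\delta-(\rho^\pm*\omega_\delta)F\big]-\delta F\,.
\]
The bracket is supported in a fixed compact set and is uniformly $o(1)\rho_\delta$. Using (\ref{cs}) and $\rho_\delta\ge\delta$, we obtain in the limit
\[
\int N_F^2\,d\PP^\pm\le3(T+2)\|u-F\|_{L^2}^2\,.
\]
By a), we also have $\int|N_u-N_F|^2d\PP^\pm\le(T+2)\|u-F\|_{L^2}^2$. Letting $F\to u$ in $L^2$, we get $N_u=0$ a.e., which is c).\fin

We disintegrate $\PP^\pm=\int\PP^\pm_x\,dx$ with respect to $x=X(T_1)$, and we define a measure on pairs $(\gamma^+,\gamma^-)$ by
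\[
\Pi=\int\PP_x^+\otimes\PP_x^-\,dx\,.
\]
By b), the masses of $\PP_x^\pm$ are bounded, so the marginals of $\Pi$ are at most $C\,\PP^\pm$. We write $(X^\pm,Z^\pm)$ for the position of $\gamma^\pm$, and $d=Z^+-Z^-$ for the gap.

\begin{Lemma}\label{stick}
For $\Pi$-a.e.\ pair the following holds. If $t_0\in[-1,T_1)$ and $\inf_{[t_0,T_1]}d>0$, then $X^+=X^-$ on $[t_0,T_1]$.
\end{Lemma}
{\bf Proof.} $\bullet$ Reduction to two separated bundles. By continuity of $X^\pm$, it is enough to consider rational $t_0$. If the gap is positive at $t$, then
\[
Z^+(t-)\ge Z^+(t)>Z^-(t)\ge Z^-(t-)\,,
\]
so a rational constant separates $Z^+$ from $Z^-$ near $t$. By compactness, there is a step function $\kappa$, with rational values and rational break points, such that $Z^+>\kappa>Z^-$ on $[t_0,T_1]$.

There are countably many such functions. We may thus fix $t_0$, $\kappa$ and $R\in\mathbb N$, and consider only the pairs in $\Omega^+\times\Omega^-$, where
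\[
\Omega^\pm=\big\{\gamma:\ \pm(Z^\pm-\kappa)>0\ \mbox{ and }\ |X|,|Z^\pm|\le R\ \mbox{ on }[t_0,T_1]\big\}\,.
\]
Let $\tilde\PP^\pm$ be the restriction of $\PP^\pm$ to $\Omega^\pm$. For $t\in[t_0,T_1]$, let $n^\pm(t,x,z)\le\rho^\pm$ be the density of the image of $dt\otimes\tilde\PP^\pm$ in a). We set
\[
\alpha^\pm=\int n^\pm dz,\qquad j^\pm=\int u_1n^\pm dz,\qquad A_t^\pm(x)=\tilde\PP^\pm\big(X(t)<x\big)\,.
\]
Then $\alpha^\pm\le2R$ and $j^\pm\in L^2$. The law of $X(t)$ is weakly continuous in $t$, so it has a density at most $2R$ for every $t$, and $A^\pm$ is continuous in $(t,x)$. By c),
\[
\partial_xA^\pm=\alpha^\pm,\qquad\partial_tA^\pm=-j^\pm\,.
\]

\noindent$\bullet$ Conserved labels. Consider a typical point $(t,x)$ with $\alpha^+\alpha^->0$. If $n^+(t,x,z)>0$ and $n^-(t,x,z')>0$, then $z>\kappa(t)>z'$, and by monotonicity
\[
0<\rho(t,x,z)\le\rho(t,x,z')<1\,.
\]
Both $n^\pm(t,x,\cdot)$ are therefore concentrated on $J(t,x)$, where $u_1=a$. In particular $j^\pm=a\alpha^\pm$ at such a point. Since $j^\pm=0$ wherever $\alpha^\pm=0$, we obtain in all cases
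\begin{equation}\label{nocross}
(u_1\alpha^\mp-j^\mp)\,n^\pm=0\qquad\mbox{a.e.}
\end{equation}
For $\tilde\PP^\pm$-a.e.\ path, $t\mapsto A_t^\mp(X(t))$ is absolutely continuous with derivative $\dot X\alpha^\mp-j^\mp$. This follows by mollifying $A^\mp\in H^1_{loc}\cap C^0$, since the law of $X(t)$ has a bounded density and $\dot X\in L^2(dt\otimes\tilde\PP^\pm)$. By (\ref{nocross}) this derivative vanishes. Hence
\begin{equation}\label{label}
A_t^-(X^+(t))\ \mbox{ and }\ A_t^+(X^-(t))\ \mbox{ are constant on $[t_0,T_1]$ for a.e.\ path.}
\end{equation}

\noindent$\bullet$ Conclusion. Fix $t\in[t_0,T_1]$. Let $S$ be the countable set of values which are taken more than once by one of the four nondecreasing functions $A_t^\pm$, $A_{T_1}^\pm$. The law of $A^\pm_{T_1}(X(T_1))$ under $\tilde\PP^\pm$ has no atoms. Hence, for $\Pi$-a.e.\ pair in $\Omega^+\times\Omega^-$, the common endpoint $x=X^\pm(T_1)$ satisfies
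\[
\lambda^\pm:=A_{T_1}^\pm(x)\notin S\,.
\]
For such a pair put $y=X^+(t)$. By (\ref{label}) we have $A_t^-(y)=\lambda^-$. Using $\lambda^-\notin S$, and (\ref{label}) for $\tilde\PP^+$-a.e.\ path, we find
\[
A_t^+(y)=\tilde\PP^+\big(A_t^-(X(t))<\lambda^-\big)=\tilde\PP^+\big(A_{T_1}^-(X(T_1))<\lambda^-\big)=A_{T_1}^+(x)=\lambda^+.
\]
But (\ref{label}) also gives $A_t^+(X^-(t))=\lambda^+$, and $\lambda^+\notin S$. Thus $X^-(t)=y=X^+(t)$. We apply this to all rational $t$ and conclude by continuity.\fin

\noindent{\bf Proof of Theorem \ref{thrigid}.} Suppose that $0<\rho_T^+<1$ on a set of positive measure. For $K$ large, b) gives
\[
\Pi\big(d(T_1)>0\big)=\int dx\iint_{z>z'}(\one_K\rho_T^+)(x,z)\,(\one_K\rho_T^-)(x,z')\,dz\,dz'>0\,.
\]
We set
\[
\Lambda=\int_{-1}^{T_1}|b(t,X^+)|\,\one_{\{Z^+\in J(t,X^+)\}}\,dt\,.
\]
By a), the integral of $\Lambda$ over the heavy paths with $\sup|X|\le R$ is at most $\int_{-1}^{T_1}\int_{-R}^R|b||J|\,dx\,dt$. So $\Lambda<\infty$ a.e.

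By a) again, almost every path spends zero time in $\{\rho^\pm=0\}$ and in any given Lebesgue null set. We use this for the null set where the first condition in (\ref{affine}) fails, and for $\{t<0,\ 0<\rho<1\}$. We fix a pair with $d(T_1)>0$ which has all these properties and satisfies c) and Lemma \ref{stick}.

Let $t_*$ be the infimum of the $t_0\in[-1,T_1)$ such that $\inf_{[t_0,T_1]}d>0$. Since $d$ is constant on $[T+\frac12,T_1]$, we have $t_*\le T+\frac12$. On $(t_*,T_1]$ we have $X^+=X^-=:X$. For a.e.\ $t$ in this interval,
\begin{equation}\label{inJ}
0<\rho(t,X,Z^+)\le\rho(t,X,Z^-)<1\,,
\end{equation}
and therefore $u_2(t,X,Z^+)-u_2(t,X,Z^-)=b(t,X)\,d(t)$. The measures $L$ of both paths can only decrease the gap. Hence
\[
d(t)\le d(t_0)+\int_{t_0}^t|b(\tau,X)|\,d(\tau)\,d\tau\qquad\mbox{for }t_*<t_0\le t\le T_1\,.
\]
Gronwall's lemma and (\ref{inJ}) give $d\ge e^{-\Lambda}d(T_1)$ on $(t_*,T_1]$.

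If $t_*>-1$, then $d(t_*-)\ge d(t_*)\ge e^{-\Lambda}d(T_1)>0$, which contradicts the definition of $t_*$. So $t_*=-1$, and (\ref{inJ}) holds for a.e.\ $t\in(-1,0)$. This contradicts the choice of the pair.\fin

\section{Relative Energy Controls : Proof of Theorem \ref{thws}}\label{secws}
We denote by $\Psi_R[f]$ the integral in (\ref{muskat}) restricted to $1/R<|h|<R$. It converges pointwise to $\Psi[f]$ as $R\to\infty$.

\begin{Lemma}\label{lemL2}
For $f\in L^2(\R)$ we have $\|\sup_R|\Psi_R[f]|\|_{L^2}\le C\|f\|_{L^2}$. In particular $\Psi_R[f]\to\Psi[f]$ in $L^2$.
\end{Lemma}
{\bf Proof.} Let $M$ be the Hardy--Littlewood maximal operator and put $\lambda=(M|f|^{3/2})^{2/3}$, so that $\lambda\ge|f|$ a.e. The range $|h|\le\lambda(x)$ contributes at most $C\lambda(x)$.

For $|h|>\lambda(x)$ we use $|\arctan\tau-\tau|\le|\tau|^{3/2}$. The linear term is controlled by the maximal Hilbert transform $\mathcal H^*f(x)$. The remainder is at most
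\[
\int_{|h|>\lambda(x)}\frac{|f(x)-f(y)|^{3/2}}{|h|^{3/2}}\,dy\le C\lambda(x)\,.
\]
We conclude because $M$ is bounded on $L^{4/3}$ and $\mathcal H^*$ is bounded on $L^2$.\fin

\noindent{\bf Proof of Theorem \ref{thws} i).} Here primes denote derivatives in space, and double integrals are limits of integrals over $1/R<|h|<R$. We set
\[
p=Qf,\qquad q=Qg,\qquad r=g'(x)+g'(y)-2q=h\,(\partial_x-\partial_y)q\,.
\]
The cancellation between the three terms of $r$ gives
\begin{equation}\label{rbound}
|r|\le\min\big(4\|g'\|_{L^\infty},\,|h|\,\|g''\|_{L^\infty}\big),\qquad\int\frac{r^2}{h^2}\,dy\le16\|g'\|_{L^\infty}\|g''\|_{L^\infty}\,.
\end{equation}

\noindent$\bullet$ Three identities. Lemma \ref{lemL2} and symmetrization give
\begin{equation}\label{id1}
\int g'\,\Psi[f]\,dx=\frac1{4\pi}\iint(r+2q)\arctan p\,.
\end{equation}
Next,
\[
\partial_x\Psi_R[g]=\frac1{2\pi}\int_{1/R<|h|<R}\frac{g'(x)-g'(y)}{h\,(1+q^2)}\,dy
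\]
is bounded in $L^2$. Indeed, the range $|h|<1$ is controlled by $\|g''\|_{L^2}$. On $|h|>1$ we get a truncated Hilbert transform of $g'$, up to an integrand bounded by $4\|g\|_{L^\infty}^2|g'(x)-g'(y)|\,|h|^{-3}$. Hence $\partial_x\Psi_R[g]\rightharpoonup\partial_tg$ in $L^2$, and $\partial_tg\in L^\infty(0,T;L^2)$.

The integrand above is $(\partial_x+\partial_y)\arctan q$. If we replace it by $(\partial_x-\partial_y)\arctan q$, which is antisymmetric in $(x,y)$, the integral changes by boundary terms of size $O(1/R)$ in $L^2$. Therefore
\begin{equation}\label{id2}
\int(f-g)\,\partial_tg\,dx=\frac1{4\pi}\iint\frac{r\,(p-q)}{1+q^2}\,.
\end{equation}
Finally,
\begin{equation}\label{id3}
\iint\big((r+2q)\arctan q-\log(1+q^2)\big)=0\,.
\end{equation}
Indeed, the integrand is $(\partial_x-\partial_y)(h\,\Theta(q))$, where $\Theta(q)=\int_0^q\arctan\tau\,d\tau\le q^2/2$. The boundary terms are bounded by $C|h|\int q^2dx\le C\min(|h|,|h|^{-1})\|g\|_{H^1}^2$, and they vanish in the limit.

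\medskip
\noindent$\bullet$ Estimate of $w=f-g$. By Lemma \ref{lemL2} we have $\partial_tf\in L^\infty(0,T;H^{-1})$, so we may test (\ref{muskat}) with $g$. Together with (\ref{energy}), this gives
\[
\frac12\|w(t)\|_{L^2}^2\le\frac12\|w(0)\|_{L^2}^2+\int_0^t\Big(-D(f)+\int g'\,\Psi[f]\,dx-\int w\,\partial_tg\,dx\Big)d\tau\,.
\]
By (\ref{id1})--(\ref{id3}), the expression in parentheses equals $\frac1{4\pi}\iint(-A+rB)$, where
\[
A=\int_q^p\frac{2(\lambda-q)}{1+\lambda^2}\,d\lambda,\qquad B=\int_q^p\Big(\frac1{1+\lambda^2}-\frac1{1+q^2}\Big)d\lambda\,.
\]
We have
\[
A\ge\frac{\min(1,|p-q|^2)}{1+(1+\|g'\|_{L^\infty})^2},\qquad|B|\le|p-q|\min(1,|p-q|)\,.
\]
Young's inequality gives $-A+rB\le Cr^2|w(x)-w(y)|^2/h^2$. By (\ref{rbound}), the integral of the right-hand side is at most $C\|g''\|_{L^\infty}\|w\|_{L^2}^2$. We conclude by Gronwall's lemma.\fin

\noindent{\bf Proof of Theorem \ref{thws} ii).} Fix $\kappa>0$. Set $u=u[\chi_f]$, $\tilde f=\max(f,\kappa)$ and $\tilde\sigma=\one_{\{\kappa<z<f\}}$. We test (\ref{kin}) with $\eta(z)\theta(x/R,z/R)$, where $\theta$ is a cutoff equal to $1$ near the origin and $\eta$ is a smooth approximation of $(z-\kappa)_+$, with $\eta=0$ for $z\le\kappa$ and $0\le\eta'\le1$.

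The terms containing derivatives of $\theta$ vanish as $R\to\infty$. This is because $\eta/R$ is bounded on their support, $\tilde\sigma\in L^\infty_tL^2$, $u\in L^2$ by Lemma \ref{lemD}, and $m$ is finite. Since $m\ge0$, we obtain
\[
\frac12\|(f(t)-\kappa)_+\|_{L^2}^2\le\frac12\|(f(0)-\kappa)_+\|_{L^2}^2+\int_0^t\!\iint\tilde\sigma u_2\,dx\,dz\,d\tau\,.
\]
At a time when $D(f)<\infty$, we compute the inner integral from (\ref{dxpsi}) and (\ref{ell}), as in Lemma \ref{lemD}. Fubini's theorem applies by the Cauchy--Schwarz inequality, since $D(\tilde f)\le D(f)$. We find
\begin{align*}
\iint\tilde\sigma u_2\,dx\,dz=-\frac1{8\pi}\iint\Big(&\ell_h(\tilde f(x)-f(y))+\ell_h(\tilde f(y)-f(x))\\
&-\ell_h(\tilde f(x)-f(x))-\ell_h(\tilde f(y)-f(y))\Big)dx\,dy\,.
\end{align*}
The integrand is symmetric. It vanishes if $f(x),f(y)\le\kappa$, and it is nonnegative if $f(x),f(y)>\kappa$. If $f(x)>\kappa\ge f(y)$, it is at least $\ell_h(f(x)-f(y))-\ell_h(\kappa-f(y))\ge0$.

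So $f(0)\le\kappa$ implies $f(t)\le\kappa$. The reflection $z\mapsto-z$ shows that $-f$ is also an entropy solution, which gives the lower bound.\fin

\section{Compactness and Global Existence : Proof of Theorems \ref{thexist} and \ref{thcomp}}\label{secexist}
Let $G_\tau$ be the heat kernel of $\R^2$, with $G_0=\delta_0$. For $0<\varepsilon<1$ we denote by $S_\varepsilon$ the convolution with $G_\varepsilon-G_{1/\varepsilon}$, and we let $S_0$ be the identity. By Theorem \ref{thvel} i), for $\rho\in\M_E$ and $j=1,2$,
\begin{equation}\label{lowfreq}
\big\|\nabla\big(S_\varepsilon^j\psi[\rho]-G_{j\varepsilon}*\psi[\rho]\big)\big\|_{L^\infty}\le C(E)\sqrt\varepsilon\,.
\end{equation}
We write $\psi_\varepsilon[f]=S_\varepsilon^2\psi[\chi_f]$.

\begin{Lemma}\label{approx}
For $0<\varepsilon<1$ and $f_0\in C_c^\infty(\R)$, there is a solution $f\in C([0,\infty);L^1\cap L^2)$ of
\begin{equation}\label{ap1}
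\partial_tf=\partial_x\big(\psi_\varepsilon[f](x,f)\big)+\varepsilon\partial_x^2f,\qquad f(0)=f_0\,.
\end{equation}
With $m=\varepsilon|\partial_xf|^2\delta_{\{z=f\}}$, it satisfies
\begin{equation}\label{ap2}
\partial_t\chi_f+\dv\big(\chi_f\,S_\varepsilon^2u[\chi_f]\big)=\partial_zm+\varepsilon\partial_x^2\chi_f\,,
\end{equation}
\begin{equation}\label{ap3}
\frac12\|f(t)\|_{L^2}^2+\int_0^t\|S_\varepsilon u[\chi_f]\|_{L^2}^2\,d\tau+m\big((0,t)\times\R^2\big)\le\frac12\|f_0\|_{L^2}^2\,.
\end{equation}
\end{Lemma}
{\bf Proof.} We have $\psi_\varepsilon[f]=K_\varepsilon*\sigma$, where $\sigma=\chi_f-\one_{\{z<0\}}$ and $K_\varepsilon$ is the Schwartz function on $\R^2$ with symbol
\[
i\eta_1|\eta|^{-2}\big(e^{-\varepsilon|\eta|^2}-e^{-|\eta|^2/\varepsilon}\big)^2,\qquad\eta\in\R^2\,.
\]
Since $|\sigma|\le1$, all derivatives of $\psi_\varepsilon[f]$ are bounded independently of $f$. Moreover, for every multi-index $\beta$,
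\[
\sup_z\big|\partial^\beta(\psi_\varepsilon[f]-\psi_\varepsilon[g])\big|\le\Big(\sup_z|\partial^\beta K_\varepsilon|\Big)*|f-g|\,.
\]
So the map $f\mapsto\psi_\varepsilon[f](\cdot,f)$ is globally Lipschitz on $L^1\cap L^2$ and vanishes at $0$, and its value has $H^1$ norm at most $C_\varepsilon\|f\|_{H^1}$. Picard iteration in Duhamel's formula gives a global solution. The energy estimates for the heat equation then give $f\in L^2_tH^1$, and next $f\in L^2_tH^2\cap H^1_tL^2$, locally in time.

Testing (\ref{ap2}) with a function $k(z)$ gives exactly (\ref{ap1}) multiplied by $k(f)$, so (\ref{ap2}) follows from the chain rule. Finally, by Plancherel's theorem,
\[
-\int\partial_xf\,\psi_\varepsilon[f](x,f)\,dx=\iint\sigma\,\partial_x\psi_\varepsilon[f]\,dx\,dz=-\|S_\varepsilon u[\chi_f]\|_{L^2}^2\,.
\]
Multiplying (\ref{ap1}) by $f$, we obtain (\ref{ap3}) with equality.\fin

By (\ref{trace}) and Lemma \ref{lemD}, entropy solutions satisfy (\ref{ap1})--(\ref{ap3}) with $\varepsilon=0$. We call them {\it $0$-solutions}, and we call {\it $\varepsilon$-solutions} those given by Lemma \ref{approx}.

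\begin{Proposition}\label{key}
Let $0\le\varepsilon_n<1$ with $\varepsilon_n\to0$, and let $f^n$ be $\varepsilon_n$-solutions with $f^n(0)\to f_0$ in $L^2$. For every bounded sequence $T_n\ge0$, the sequence $f^n(T_n)$ is precompact in $L^1_{loc}(\R)$.
\end{Proposition}
{\bf Proof.} We pass to subsequences freely, and we assume $T_n\to T$. Let $E$ be an upper bound for $\frac12\|f^n(0)\|_{L^2}^2$.

We freeze the solutions outside $[0,T_n]$. That is, we set $\chi^n=\chi_{f^n(t)}$ for $0\le t\le T_n$, $\chi^n=\chi_{f^n(0)}$ for $t<0$, and $\chi^n=\chi_{f^n(T_n)}$ for $t>T_n$. We restrict $m^n$ to $0<t<T_n$, and we put $u^n=\one_{(0,T_n)}S_{\varepsilon_n}^2u[\chi^n]$. Since $f^n$ is continuous in time,
\begin{equation}\label{frozen}
\partial_t\chi^n+\dv(\chi^nu^n)=\partial_zm^n+\varepsilon_n\one_{(0,T_n)}\partial_x^2\chi^n\qquad\mbox{in }\mathcal D'(\R^3)\,.
\end{equation}

\noindent$\bullet$ The limit equation. For $\varphi\in C_c^\infty(\R^2)$, the functions $t\mapsto\iint\varphi\,\chi^n(t)$ have uniformly bounded variation, by (\ref{frozen}), (\ref{ap3}) and Theorem \ref{thvel} i). By Helly's theorem and a diagonal argument, $\chi^n(t)$ converges weakly-$*$ to some $\rho(t)\in\M_E$ for every $t$. We choose a Borel representative of $\rho$ which is nonincreasing in $z$.

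We may also assume that $m^n\rightharpoonup m$, and that $(G_{\varepsilon_n}*\chi^n)^2$ has a weak-$*$ limit $\overline{\rho^2}$. Since $G_{\varepsilon_n}*\chi^n\rightharpoonup\rho$, convexity gives $\overline{\rho^2}\ge\rho^2$. For every test function $\varphi$, the commutator $G_{\varepsilon_n}*(\varphi\chi^n)-\varphi\,(G_{\varepsilon_n}*\chi^n)$ tends to $0$ in $L^1$. Hence
\[
\chi^n\,(G_{2\varepsilon_n}*\chi^n)\rightharpoonup\overline{\rho^2}\,.
\]
Set $v=u[\rho]+\rho e_2$ and $u=\one_{(0,T)}u[\rho]$. Theorem \ref{thvel} i) and ii), the bound (\ref{lowfreq}) and dominated convergence in time give, for $j=1,2$ and all finite $p$,
\begin{equation}\label{strong}
S_{\varepsilon_n}^ju[\chi^n]+(G_{j\varepsilon_n}*\chi^n)\,e_2\to v\qquad\mbox{strongly in }L^p_{loc}(\R^3)\,.
\end{equation}
In particular $u_1^n\to u_1$ strongly. On $0<t<T$, we also deduce from (\ref{strong}) that
\[
\chi^nu^n\rightharpoonup\rho u-\big(\overline{\rho^2}-\rho^2\big)e_2,\qquad|S_{\varepsilon_n}u[\chi^n]|^2\rightharpoonup|u|^2+\overline{\rho^2}-\rho^2\,.
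\]
By the first limit, (\ref{genkin}) holds with the nonnegative measure
\[
\tilde m=m+\one_{(0,T)}\big(\overline{\rho^2}-\rho^2\big)\,.
\]
The sign of the second term comes from the heavy fluid lying below the light one. By the second limit and (\ref{ap3}), $u\in L^2(\R^3)$ and $\tilde m$ is finite.

\medskip
\noindent$\bullet$ The horizontal velocity in the mixing zone. Let $k,l\in C_c^\infty(\R)$, with the support of $l$ below the support of $k$. We consider the vector fields in the $(t,x)$-plane
\[
U^n=\int k(z)\,\chi^n\,(1,u_1^n)\,dz,\qquad V^n=\int l(z)\,(1-\chi^n)\,(1,u_1^n)\,dz\,.
\]
By (\ref{frozen}),
\[
\dv_{t,x}U^n=\int k'\chi^nu_2^n\,dz-\int k'\,m^n(\cdot,\cdot,dz)+\partial_x\big(\varepsilon_n\one_{(0,T_n)}k(f^n)\,\partial_xf^n\big)\,.
\]
The first two terms are locally bounded measures. The last one is absent if $\varepsilon_n=0$, and otherwise it is $O(\sqrt{\varepsilon_n})$ in $H^{-1}$ by (\ref{ap3}). The same holds for $V^n$, since $\dv u^n=0$.

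Because $\chi^n$ is the characteristic function of a subgraph, one of the two vectors $U^n$, $V^n$ vanishes at each point. Thus $\det(U^n,V^n)=0$. Lemma \ref{divcurl} and the strong convergence of $u_1^n$ give, for a.e.\ $(t,x)$,
\[
\iint k(z)\,l(z')\,\rho(z)\,(1-\rho(z'))\,\big(u_1(z)-u_1(z')\big)\,dz\,dz'=0\,.
\]
We let $k$ and $l$ range over countable dense families on either side of each rational number. It follows that $\rho(z)(1-\rho(z'))(u_1(z)-u_1(z'))=0$ for a.e.\ $z>z'$. So, for a.e.\ $(t,x)$, the function $u_1(t,x,\cdot)$ is a.e.\ equal to a constant $a(t,x)$ on $J(t,x)$.

\medskip
\noindent$\bullet$ The vertical velocity in the mixing zone. Fix a typical $t\in(0,T)$ and an open interval $I$ with rational endpoints. Let $F_I=\{x:\ I\subset J(t,x)\}$. The Lipschitz functions $a_k=\int k'\psi\,dz$ of Theorem \ref{thvel} iii), associated with $\rho(t)$, satisfy
\begin{equation}\label{akprime}
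a_k'(x)=\int k'(z)\,u_2(t,x,z)\,dz\qquad\mbox{for a.e.\ }x\,.
\end{equation}
If $k=\phi'$ with $\phi\in C_c^\infty(I)$, the previous step gives $a_k=0$ a.e.\ on $F_I$. Hence also $a_k'=0$ a.e.\ on $F_I$, that is, $\int\phi''u_2\,dz=0$. Using countably many $\phi$, we see that $u_2(t,x,\cdot)$ is affine on $I$ for a.e.\ $x\in F_I$. Since $I$ is arbitrary, $u_2=bz+c$ a.e.\ on $J(t,x)$.

We now take for $k$ a fixed bump function, translated and rescaled so that it is supported in $I$ and $\int k=1$. Then $\|\hat k\|_{L^1}=C/|I|$, and (\ref{akprime}) gives
\[
|b|=|a_k'|\le\frac C{|I|}\qquad\mbox{a.e.\ on }F_I\,.
\]
Letting $I$ exhaust the interior of $J(t,x)$, we get $|b|\,|J|\le C$, with $b=0$ when $J$ is unbounded. The functions $a,b,c$ are measurable, since they are given by moments of $u$ on $I$ wherever $I\subset J$. We set them equal to $0$ when $|J|=0$ or $t\notin(0,T)$. This proves (\ref{affine}).

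\medskip
\noindent$\bullet$ Conclusion. For $t<0$ we have $\rho=\chi_{f_0}$. Theorem \ref{thrigid}, applied to $(\rho,u,\tilde m)$, shows that the weak-$*$ limit of $\chi_{f^n(T_n)}$ takes only the values $0$ and $1$. Since it belongs to $\M_E$, it equals $\chi_g$ for some $g\in L^2$.

Weak-$*$ convergence of characteristic functions to a characteristic function is strong in $L^1_{loc}(\R^2)$. Together with the $L^2$ bound on $f^n(T_n)$, this gives $f^n(T_n)\to g$ in $L^1_{loc}(\R)$.\fin

\noindent{\bf Proof of Theorems \ref{thexist} and \ref{thcomp}.} For Theorem \ref{thexist}, we choose $f^n(0)\in C_c^\infty$ converging to $f_0$ in $L^2$, and we take $\varepsilon_n$-solutions with $\varepsilon_n\downarrow0$. For Theorem \ref{thcomp}, we take $\varepsilon_n=0$.

Fix $T>0$. By Proposition \ref{key} and the continuity of each $f^n$, the set $\{f^n(t):\ n\ge1,\ 0\le t\le T\}$ has compact closure in $L^1_{loc}$. On this closure, convergence in $L^1_{loc}$ is equivalent to convergence in $\mathcal D'$. The fluxes $\psi_{\varepsilon_n}[f^n]$ are uniformly bounded, so (\ref{ap1}) shows that the functions $t\mapsto\int\varphi f^n(t)\,dx$ are uniformly Lipschitz for each $\varphi\in C_c^\infty(\R)$. By the Arzel\`a--Ascoli theorem and a diagonal argument, a subsequence converges to some $f$ in $C([0,T];L^1_{loc})$ for every $T$. Clearly $f(0)=f_0$.

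For every $t$, Theorem \ref{thvel} ii) gives $\psi[\chi_{f^n(t)}]\to\psi[\chi_{f(t)}]$ locally uniformly. By (\ref{lowfreq}), the same is true of $\psi_{\varepsilon_n}[f^n(t)]$ after subtracting uniformly bounded constants $c_n(t)$, which do not affect (\ref{ap1}). Dominated convergence and (\ref{trace}) now show that $f$ solves (\ref{muskat}).

In $L^2_{loc}((0,\infty)\times\R^2)$, we have $\chi_{f^n}\to\chi_f$ strongly and $S_{\varepsilon_n}^ju[\chi_{f^n}]\rightharpoonup u[\chi_f]$ weakly, for $j=1,2$. We may also assume that $m^n\rightharpoonup m\ge0$. Hence (\ref{ap2}) gives (\ref{kin}) in the limit. Finally, (\ref{energy}) follows from (\ref{ap3}), lower semicontinuity and Lemma \ref{lemD}. Thus $f$ is an entropy solution with datum $f_0$.\fin

\end{document}
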